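\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\begin{document}

\title{Sharp bounds for the rectification of sets with small sumset}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A\subseteq\Z/N\Z$, $N$ prime, satisfy $|A|=\alpha N$ and $|A+A|\leq K|A|$. Green and Ruzsa showed that $A$ is Freiman isomorphic to a set of integers when $\alpha\leq(32K)^{-12K^2}$. We find the true threshold up to an absolute constant factor: it is $K4^{-K}$, and $2^{-K}$ for sets with at least $K^2$ elements. We also show that $A$ lies in an arithmetic progression of length $O(\alpha^{1/(2K-2)}N)$, and give a sharp form of this bound in terms of $|A|$ and $|A+A|$.

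The method also gives Freiman's conjectured bound for the length of a one-dimensional set $A$ of integers, up to a constant factor, whenever $|A+A|\leq|A|^2/3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

A set of residues becomes much easier to handle once we know that its elements add up in the same way as those of some set of integers. Freiman \cite{freiman} discovered that this happens for every sufficiently sparse set with few sums. We are concerned with how sparse the set has to be.

Write $kA$ for the $k$-fold sum $A+\dots+A$. A bijection between subsets of abelian groups is an \emph{$F_k$-isomorphism} (for $k=2$, a \emph{Freiman isomorphism}) if it and its inverse preserve all equations $a_1+\dots+a_k=a_1'+\dots+a_k'$. Throughout, $N$ is prime and $G=\Z/N\Z$. A set $A\subseteq G$ is \emph{rectifiable of order $k$} if it has an $F_k$-isomorphic copy in $\Z$. Let $c_k(K)$ be the infimum of the densities $\alpha=|A|/N$ of the sets with $|2A|\leq K|A|$ which have no such copy. The \emph{diameter} $\diam A$ is the least $l$ such that $A$ lies in an arithmetic progression with $l+1$ terms; we call $l$ the \emph{length} of such a progression.

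Freiman's result, reproved by Bilu, Lev and Ruzsa \cite{blr}, is that $c_2(K)>0$. Green and Ruzsa \cite{gr} proved that $c_k(K)\geq(16kK)^{-12K^2}$, and that
\begin{equation}\label{gr}
\diam A\leq 12\alpha^{1/4K^2}\sqrt{\log(1/\alpha)}\,N\qquad\text{if }\alpha\leq(16K)^{-12K^2}.
\end{equation}
The best later bounds that we know of come from the versions of Freiman's structure theorem due to Schoen \cite{schoen} and Sanders \cite{sanders} (see also Raghavan \cite{rag}). With the box principle they give $c_2(K)\geq\exp(-K\log^{O(1)}K)$ for large $K$, and an exponent $1/(K\log^{O(1)}K)$ in \eqref{gr}. Sharp results exist for two neighbouring problems. With no assumption on $2A$, Lev \cite{lev} showed that $\lceil\log_2N\rceil$ is the largest size at which all sets are rectifiable. In groups of prime exponent, the size of the span of a set with small sumset was determined by compressions \cite{gt,ez,ezl}. For a general exponent $r$ the bound $r^{(2+o(1))K}|A|$ was proved by Jing, Kong and Roy \cite{jkr}, who report an independent announcement by Fox and Pham.

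Our aim is to remove all losses from the exponents in the rectification problem. The right parameter is the following one.

\begin{definition}
For a set $A$ with $n$ elements put
\[F(x)=(x+1)n-\binom{x+1}2=\binom{n+1}2-\binom{n-x}2.\]
We write $d$ for the largest integer $d\leq n-1$ such that $|2A|\geq F(d)$, and $t=n-d$.
\end{definition}

If $|2A|\leq Kn$, then $d\leq2K-2$ and $d\leq K-1+2K^2/n$. If $|2A|\leq n^2/3$, then $t\geq n/2$. In the theorems below $C$ is an absolute constant, as are the constants implied by $O$, $\ll$ and $\asymp$.

\begin{theorem}\label{thm1}
Let $A\subseteq G$ have $n=\alpha N$ elements, $2\leq n\leq N/2$, and let $|2A|\leq Kn$. Then
\[\diam A\ll\alpha^{1/d}N\leq\alpha^{1/(2K-2)}N.\]
More precisely, we have
\begin{equation}\label{diam}
\diam A\leq\delta N,\qquad\text{where }\delta=2\left(\frac{Ct}{dN}\right)^{1/d},
\end{equation}
provided that $\delta\leq1/3$ or $|2A|\leq n^2/3$. For every $n$ and $1\leq d<n$, the bound \eqref{diam} becomes false if $C<d/(d+1)$.
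\end{theorem}

\begin{theorem}\label{thm2}
Let $A\subseteq G$ have $n\geq2$ elements. Then $A$ is rectifiable of order $k\geq3$ if $N>Ctk^d$, and of order $2$ if $N>C^{n/t}t2^d$.

Conversely, if $k\geq2$, $1\leq d<n$ and $n\leq N\leq(n-d)k^d$, then some $n$-element set $A\subseteq G$ with $|2A|\leq F(d)$ is not rectifiable of order $k$.
\end{theorem}

\begin{theorem}\label{thm3}
For $K\geq1$ we have
\[c_2(K)\asymp K4^{-K}.\]
If only sets with $|A|\geq K^2$ are considered, the infimum is $\asymp2^{-K}$. For $k\geq3$ and $K\geq C$ we have $c_k(K)\geq(2K-1)k^{2-2K}$, with asymptotic equality as $2K\to\infty$ through the integers.
\end{theorem}

We do not determine the best $C$. Also, for $k=2$ and $|2A|=(\frac12-o(1))n^2$, the two halves of Theorem \ref{thm2} differ by the unbounded factor $C^{n/t}$. Some unbounded factor is needed there (see \S\ref{sec6}), and it does not affect Theorem \ref{thm3}.

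All three results come from a version of Freiman's theorem in which boxes are replaced by simplices. A \emph{simplex} in $G$, of \emph{dimension} $D$ and \emph{volume} $V=L_1\cdots L_D$, is a set
\[\Big\{g_0+\sum_{i=1}^Dv_ig_i:\ v_i\in\Z,\ v_i\geq0,\ \sum_{i=1}^D v_i/L_i\leq1\Big\}\]
with $g_i\in G$ and real \emph{lengths} $L_i\geq1$. Write $\log^+x=\max(\log x,0)$.

\begin{theorem}\label{thm4}
Every nonempty set $A\subseteq G$ lies in a simplex with
\[D+2\log^+(V/t)\leq d+O(n/t).\]
\end{theorem}

A further consequence concerns Freiman's conjecture on the volume of a set of integers (see \S\ref{sec7}).

In \S\ref{sec2} we pass from a simplex to rectification and diameter. In \S\ref{sec3} we cover a set with small sumset by few pieces, and in \S\ref{sec4} we show that pieces which cannot be merged cheaply have almost disjoint sums. In \S\ref{sec5} we alternate between these two steps, halving the error each time until it is bounded. The theorems are deduced in \S\ref{sec6}. The idea of starting from Sanders' theorem and then counting sums piece by piece also appears in \cite{jkr}. We use the standard sumset inequalities and the geometry of numbers freely; see \cite{tv} and \cite{cassels}.

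\section{Simplices, rectification and diameter}\label{sec2}

Call an integer $f$ a \emph{dimension bound} for $A$ if every Freiman isomorphic copy of $A$ in a real vector space has affine dimension at most $f$. Freiman's lemma \cite{freiman} says that $n$ points of affine dimension $h$ have at least $F(h)$ sums. Thus $d$ is a dimension bound.

\begin{lemma}\label{geom}
Let $A\subseteq G$, $|A|\geq2$, lie in a simplex of dimension $D$ and volume $V$, and let $f\geq0$ be a dimension bound for $A$.
\begin{enumerate}
\item[(i)] If $N>2^D(k/2)^fV$, then $A$ is rectifiable of order $k$.
\item[(ii)] If $0<\delta\leq1/2$ and $N>4^D(2\delta)^{-f}V/(D+1)$, then $\diam A\leq\delta N$.
\item[(iii)] If $0<\delta<1$ and $N>(2/\delta)^DV/(D+1)$, then $\diam A\leq\delta N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $g_0=0$. Let $\phi(v)=\sum v_ig_i$ for $v\in\Z^D$, let $\Sigma\subseteq\R^D$ be the solid simplex with vertices $0$ and $L_i\mathbf e_i$, and choose $\tilde A\subseteq\Sigma\cap\Z^D$ which $\phi$ maps bijectively onto $A$.

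Any $D$ vectors of $\Sigma-\Sigma$ have determinant at most $V$ in absolute value. Indeed, by multilinearity it suffices to consider differences of vertices, and after scaling the axes these form a totally unimodular matrix. (This is Schinzel's inequality \cite{schinzel}; its use for rectification goes back to \cite{lev}.)

Let $U$ be the real span of $\tilde A-\tilde A$, and $U_k$ that of $R_k=(k\tilde A-k\tilde A)\cap\ker\phi$, so that $U_2\subseteq U_k\subseteq U$. Choose a basis of $U_2$ from $R_2$, extend it to one of $U_k$ from $R_k$, and extend that to one of $\R^D$ by unit vectors. Its determinant $\Delta$ is an integer with
\[0<|\Delta|\leq2^D(k/2)^{\dim U_k/U_2}V.\]
For $v\in\Z^D\cap U_k$ the vector $\Delta v$ is an integer combination of elements of $R_k$. So if $|\Delta|<N$, then $\phi$ vanishes on $\Z^D\cap U_k$, and the image of $\tilde A$ in the lattice $\Z^D/(\Z^D\cap U_k)$ is $F_k$-isomorphic to $A$. Taking $k=2$ we see that $h=\dim U/U_2\leq f$ whenever $N>2^DV$. Now (i) follows, since a finite subset of a lattice is $F_k$-isomorphic to a set of integers.

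In (ii) we again have $N>2^DV$. Hence $\phi$ induces a surjection from the lattice $\Lambda=(\Z^D\cap U)/(\Z^D\cap U_2)$ to $G$, and $1\leq h\leq f$. Let $\Omega$ be the body of linear forms $\theta$ on $\R^D$ with $|\theta|\leq1$ on $\Sigma-\Sigma$. Splitting it according to the vertex of $\Sigma$ at which $\theta$ is least, we find $\vol\Omega=(D+1)/V$.

We measure volumes in subspaces and quotients with respect to the lattices induced by the integral forms. The projection of $\Omega$ along $U_2^\perp$ has volume at most $4^{\dim U_2}$, since $|\theta|\leq2$ on $R_2$. The section $\Omega\cap U^\perp$ has volume at most $2^{D-\dim U}$ by Minkowski's theorem, since no nonzero integral form is interior to $\Omega$. The volume of a symmetric convex body is at most that of a central section times that of the projection along it. Using this twice, we see that the body $\Omega'=(\Omega\cap U_2^\perp)/U^\perp$ of forms on $U/U_2$ satisfies
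\[\vol(\delta\Omega')\geq\delta^h4^{h-D}(D+1)/V>2^h/N.\]
By Minkowski's theorem some nonzero $\theta\in\delta\Omega'$ is integral on the kernel of $\Lambda\to G$. Thus $\theta(v)\equiv r\phi(v)/N\pmod1$ on $\Lambda$, for some $r\in G$. As $|\theta|\leq\delta<1$ on the spanning set $\tilde A-\tilde A$, we have $r\neq0$, and $\{ra:a\in A\}$ lies in an interval of length at most $\delta N$.

For (iii) apply the last step directly to $\Omega$ and $\Z^D$.
\end{proof}

\section{Popular shifts and covering}\label{sec3}

Sanders' theorem covers a set of doubling $u$ by many translates of a progression of very small dimension. We shall reduce the number of translates to a little more than $u$, while keeping the dimension well below $u$.

\begin{definition}
Elements $q_1,\dots,q_r\in G$ and positive integers $L_1,\dots,L_r$ define a \emph{norm}
\[\|x\|=\min\Big\{\sum|v_i|/L_i:\ v\in\Z^r,\ \sum v_iq_i=x\Big\}\in[0,\infty]\]
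of \emph{rank} $r$ and \emph{volume} $L_1\cdots L_r$. To \emph{adjoin} an element is to add it to the $q_i$, with $L_i=1$. To \emph{dilate} by a positive integer $h$ is to multiply every $L_i$ by $h$.
\end{definition}

A norm is symmetric and subadditive, and neither operation increases it. Dilation divides the norm by $h$ and multiplies the volume by $h^r$.

Given a norm, call $x$ \emph{$\eta$-popular for $S$} if there is an injection $\sigma_x$ into $S$, defined on at least $\eta|S|$ elements of $S$, such that $\|\sigma_x(y)-y-x\|\leq1$ throughout. The first lemma is in the spirit of Chang's use of dissociated sets \cite{chang}.

\begin{lemma}\label{popular}
Let $S\neq\emptyset$ be covered by $M\geq2$ balls of radius $2$. After adjoining $O(\eta^{-1}\log M)$ suitable elements, all elements which were $\eta$-popular for $S$ have norm $O(\log M)$.
\end{lemma}

\begin{proof}
Put $l=\lfloor\log_2M\rfloor+1$. Let $T$ be a maximal set of popular elements such that no signed sum of between $1$ and $2l$ distinct members has norm at most $2l+4$. Once $T$ is adjoined, every popular element has norm at most $4l+4$. We show that $\eta|T|<6l$.

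Suppose not. Draw an edge of colour $x$ from $y$ to $\sigma_x(y)$, for each $x\in T$ and each $y$ for which this is defined. This loopless multigraph on $S$ has at least $6l|S|$ edges, so it has a subgraph of minimum degree at least $6l$. At each vertex, each colour enters at most once and leaves at most once. Ignoring directions, we therefore find at least $(4l)^l$ walks of length $l$ from a fixed vertex which repeat no colour.

By averaging we can prescribe a direction for every colour so that at least $(2l)^l$ of these walks obey the prescription. Such a walk is determined by its sequence of colours, so at least $(2l)^l/l!\geq2^l>M$ sets of colours occur. Two walks with different sets end in the same ball. Subtracting, we get a signed sum over the symmetric difference of these sets with norm at most $2l+4$, a contradiction.
\end{proof}

The next lemma is the usual passage to a proper progression, as in \cite{bilu}.

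\begin{lemma}\label{proper}
Let a norm have rank $r$ and volume $V$, where $N>\exp(Cr^4)V$. There is a norm which is nowhere larger, has rank at most $r$ and volume at most $\exp(Cr^4)V$, and has the following property. If $\|hx\|\leq1$ for $h=1,\dots,H$, then $\|x\|\leq1/H$.
\end{lemma}

\begin{proof}
Let $P=\{v\in\R^r:\sum|v_i|/L_i\leq1\}$ and $\phi(v)=\sum v_iq_i$. If $3P\cap\ker\phi=\{0\}$ the property already holds, because representatives $v_h\in P$ of $hx$ must satisfy $v_{h+1}=v_h+v_1$.

Otherwise, as $N>3V$, there is a primitive $v\in3P\cap\ker\phi$. Project along $v$, and let $P'$ be the image of $P$. Since $\pm v/3\in P$, we have $\vol P'\leq\frac{3r}2\vol P$ relative to the lattice $\Z^r/\Z v$. The successive minima $\lambda_i$ of $P'$ are at most $1$, and Minkowski's second theorem gives $\prod\lambda_i^{-1}\leq3V$. By Mahler's theorem the lattice has a basis $b_i\in i\lambda_iP'$. If $y=\sum y_ib_i\in P'$, then $P'$ contains the convex hull of $\pm y$ and $\pm b_j/j\lambda_j$ ($j\neq i$), and comparing volumes gives $|y_i|\leq r!^2/\lambda_i$. So the elements $\phi(b_i)$ and the integers $\lceil r\cdot r!^2/\lambda_i\rceil$ define a norm which is nowhere larger, of rank $r-1$ and volume at most $\exp(O(r^3))V$. Repeat this at most $r$ times.
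\end{proof}

\begin{lemma}\label{cover}
Let $u$ be large, let $\emptyset\neq B_0\subseteq B\subseteq G$, and suppose that $|2B|\leq u|B|$. There is a norm of rank at most $u^{15/16+o(1)}$ and volume at most $\exp(u^{15/16+o(1)})|B|$ in which $B$ is covered by $O(u^{17/16})$ unit balls. If $N\geq\exp(\sqrt u)|B|$, we may also require that
\begin{equation}\label{thin}
\|x\|\leq\varepsilon(x):=|(B_0+x)\setminus B_0|/|B_0|\qquad\text{whenever }\varepsilon(x)\leq1/2.
\end{equation}
\end{lemma}

\begin{proof}
By Sanders \cite[Theorem 1.1]{sanders}, $2B-2B$ contains a proper symmetric coset progression $P$ of dimension at most $\log^{O(1)}u$ and size at least $\exp(-\log^{O(1)}u)|B|$. Here $P$ is either a proper progression or all of $G$; in the latter case take $q_1=1$ and $L_1=N$. The Pl\"unnecke--Ruzsa inequality gives $|P|\leq|B+P|\leq u^5|B|$. Apply Ruzsa's covering lemma, and dilate so that $P-P$ lies in the unit ball. We obtain a norm of rank $r$ and volume $V$, and a covering of $B$ by $M$ unit balls, with
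\begin{equation}\label{start}
r,\ \log(V/|B|),\ \log M\leq\log^{O(1)}u.
\end{equation}

To arrange \eqref{thin}, apply Lemma \ref{popular} to $B_0$ and dilate, so that $\varepsilon(x)\leq1/2$ implies $\|x\|\leq1$. Then apply Lemma \ref{proper}. For $x\neq0$ we have $\varepsilon(x)>0$ and $\varepsilon(hx)\leq h\varepsilon(x)$, so taking $H=\lfloor1/2\varepsilon(x)\rfloor$ gives $\|x\|\leq4\varepsilon(x)$ when $\varepsilon(x)\leq 1/2$. Dilate by $4$. The bounds \eqref{start} still hold, and later steps will only decrease the norm.

Put $Q=\lceil u^{1/16}\rceil$. We describe a step which reduces $M$; it adapts an observation of Katz and Koester \cite{kk}. Apply Lemma \ref{popular} to $B$ with $\eta=1/4Q$ and to $2B$ with $\eta=Q/2u$, both for the current norm. Adjoin both sets and dilate by $O(\log M)$. In the resulting norm $\|\cdot\|'\leq\frac12\|\cdot\|$, both kinds of popular element have norm at most $1/2$. Let $Y\subseteq B$ be maximal with $\|y-y'\|'>1$ for distinct $y,y'\in Y$. Then $|Y|\leq M$, and $|Y|$ new unit balls cover $B$.

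We claim that, for each $x$, fewer than $Q$ pairs of distinct $y,y'\in Y$ satisfy $\|y-y'-x\|\leq1$. Suppose that $(y_i,y_i')$, $1\leq i\leq Q$, are such pairs. By the separation of $Y$ the $y_i$ are distinct, as are the $y_i'$. Their differences are not popular for $B$, so two of the sets $y_i+B$, or two of the sets $y_i'+B$, share fewer than $|B|/4Q$ elements. Thus for each $i$, at least half of the $b\in B$ are such that $y_i+b$ lies in no other $y_j+B$ and $y_i'+b$ lies in no other $y_j'+B$. The map $y_i'+b\mapsto y_i+b$ on these elements shows that $x$ is $(Q/2u)$-popular for $2B$. Hence $\|y_1-y_1'\|'\leq1$, a contradiction.

Now count solutions of $y+b=y'+b'$ with $y,y'\in Y$ and $b,b'\in B$. Given $b$ and an old ball containing $b'$, there are fewer than $Q$ with $y\neq y'$. By Cauchy--Schwarz,
\[|Y|^2|B|^2\leq|2B|\,(|Y|+QM)|B|,\qquad\text{so}\qquad|Y|\leq\sqrt{2uQM}.\]
After $O(\log\log u)$ such steps we have $M\leq4uQ$. Each step adjoins at most $(Q+u/Q)\log^{O(1)}u$ elements and dilates by at most $\log^{O(1)}u$, which gives the stated rank and volume.
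\end{proof}

\section{Clusters and the size of the sumset}\label{sec4}

Suppose that $A$ is split into $m$ parts whose pairwise sumsets are disjoint and not all of $G$. Then the Cauchy--Davenport inequality gives $|2A|\geq F(m)$. We show that this is nearly true unless many parts can be merged with the help of few new generators.

\begin{definition}
A \emph{decomposition} of $A$ consists of a norm, a partition of $A$ into \emph{clusters} $A_1,\dots,A_m$, and points $x_i\in A_i$, such that the \emph{radii} $\max_{a\in A_i}\|a-x_i\|$ have sum at most $1$. For $Z\subseteq[m]=\{1,\dots,m\}$, distinct indices $j,l$ are \emph{$Z$-neighbours} if
\[\|x_j-x_l-x_z+x_{z'}\|\leq100\qquad\text{for some }z,z'\in Z.\]
We write $\nu(Z)$ for the number of indices which have a $Z$-neighbour.
\end{definition}

Call $j,l$ \emph{close} if $\|x_j-x_l\|\leq8$, and let $E_0$ be the set of indices close to some other index. Every member of $E_0$ has a $Z$-neighbour if $Z\neq\emptyset$, and so does every member of $Z$ if $|Z|\geq2$. We write
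\[n_i=|A_i|,\qquad e_{ij}=|A_i+A_j|-(n_i+n_j-1).\]

\begin{lemma}\label{merge}
Consider a decomposition of rank $r$ and volume $V_0$ with $m$ clusters. Let $Z\subseteq[m]$ and $\nu=\nu(Z)$.
\begin{enumerate}
\item[(i)] There is a decomposition with at most $m-\nu/2$ clusters, of rank $r+|Z|$ and volume $(1+101\nu)^{r+|Z|}V_0$.
\item[(ii)] $A$ lies in a simplex with $V\geq V_0$ and
\[D+2\log(V/V_0)\leq m-\nu/4+O\big(|Z|+(r+1)\log(r+2)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $\nu$ non-isolated vertices of the graph of $Z$-neighbours can be covered by disjoint stars with at least two vertices each. Fuse the clusters of each star, keeping the point $x_l$ of its centre. At most $m-\nu/2$ clusters remain, and at most $\nu/2$ of them are fused. Each element of the $l$-th cluster has the form $x_l+y$ or, if it is fused, $x_l+x_z-x_{z'}+y$ with $z,z'\in Z$. Here $\|y\|\leq\rho_l$, where $\sum\rho_l\leq R:=1+100\nu$. For (i), adjoin the $x_z$ and dilate by $1+101\nu$.

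For (ii), put $g_l=x_l-\sum_i\lfloor\rho_lL_i\rfloor q_i$. Then $x_l+y=g_l+\sum v_iq_i$ with $0\leq v_i\leq2\rho_lL_i$. Put $\varepsilon_l=\rho_l/10R$. Take the simplex with $g_0=0$ and the following generators: $q_i$ with length $20rRL_i$; both $x_z$ and $-x_z$ with length $20$, for $z\in Z$; and $g_l$ with length $(\frac9{10}-\varepsilon_l)^{-1}$ if the cluster is fused and $(1-\varepsilon_l)^{-1}$ if not. It contains $A$. As $\sum\varepsilon_l\leq1/10$,
\[D+2\log(V/V_0)\leq m-\tfrac12\nu+\nu\log\tfrac{10}9+2r\log R+O\big(|Z|+(r+1)\log(r+2)\big).\]
Finally $2r\log R\leq\nu/10+O(r\log(r+2))$.
\end{proof}

A \emph{relation} consists of two disjoint pairs of indices $\{v,p\}$ and $\{k,l\}$, its \emph{sides}, with $\|x_v+x_p-x_k-x_l\|\leq8$. Here and below the two members of a pair may coincide.

\begin{lemma}\label{random}
Suppose that $v$ occurs in $M$ relations, no two of which have a common side. Put each index occurring in them into $Z$ independently with probability $\pi$. Then $v$ has a $Z$-neighbour with probability at least $1-\exp(-\pi^2\sqrt M/6)$.
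\end{lemma}

\begin{proof}
The indices $p$ are distinct, and the sides $\{k,l\}$ cover at least $\sqrt M$ indices. So we can select at least $\sqrt M/2$ of the relations and name their members so that the $k$ are distinct. Each set $\{p,k\}$ then meets at most two others, and at least $\sqrt M/6$ of these sets are pairwise disjoint. If one of them lies in $Z$, then $v$ is a $Z$-neighbour of the corresponding $l$.
\end{proof}

\begin{lemma}\label{count}
Let $u$ be large and $2A\neq G$. Suppose that a decomposition and a nonempty set $X\subseteq[m]$ satisfy
\[\nu(X\cup Z)\leq u+u^{1/8}|Z|\qquad\text{for all }Z\subseteq[m].\]
\begin{enumerate}
\item[(i)] We have $|2A|\geq F(m)-O(un)$.
\item[(ii)] Suppose that $X\supseteq E_0$, and put $A_0=\bigcup_{i\in X}A_i$. The unordered pairs from $\{0\}\cup([m]\setminus X)$ can be divided into good and bad ones so that $\{0,0\}$ is good, at most $2u$ pairs $\{0,j\}$ are bad, and
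\[\sum_{\rm good}e_{ij}+\sum_{\rm bad}(n_i+n_j)\leq|2A|-F(m)+O(un).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $q=u^{1/8}$, and call an index \emph{crowded} if it is close to more than $q$ indices, itself included. Let $Z_0$ be a maximal set of crowded indices whose points $x_z$ are more than $16$ apart. Since $|E_0|\leq\nu(X)\leq u$, we have $|Z_0|\leq u/q$. So $Z_1=X\cup Z_0$ satisfies
\begin{equation}\label{sep}
\nu(Z_1\cup Z)\leq2u+q|Z|\qquad\text{for all }Z.
\end{equation}
Let $X'$ consist of $X$ and the crowded indices. Then $|X'|\leq2u$, and in (ii) we have $X'=X$. Put $A_0=\bigcup_{i\in X'}A_i$; each of its elements is within $17$ of some $x_z$ with $z\in Z_1$. Renumber so that the indices outside $X'$ are $1,\dots,m'$, with $n_1\geq\dots\geq n_{m'}$. Let $E$ be the set of those which have a $Z_1$-neighbour, so that $|E|\leq2u$. Replacing elements by nearby points $x_i$, we obtain the following fact for $0\leq i,j,k,l\leq m'$.
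\begin{quote}
$(*)$ Suppose that $A_i+A_j$ meets $A_k+A_l$, where $j\geq1$ and $l\neq j$. Then $j$ has a $(Z_1\cup Z)$-neighbour whenever $Z\supseteq\{i,k\}\setminus\{0\}$. If $i=k$, then $j\in E$.
\end{quote}

Call a pair $(i,j)$, $0\leq i\leq j\leq m'$, \emph{bad} if $j\in E$, or if $A_i+A_j$ meets some $A_k+A_l$ with $k\leq l$, $k<i$ and $l\neq j$. Call it \emph{good} otherwise. The assertions about $\{0,0\}$ and $\{0,j\}$ are clear. The main point is to prove that
\begin{equation}\label{bad}
b:=\#\{(i,j)\text{ bad}:\ j\notin E,\ i\leq h\}\leq16uh\qquad(1\leq h\leq m').
\end{equation}

Suppose that $b>16uh$. For each pair counted, choose $(k,l)$ as in the definition; by $(*)$ we also have $l\neq i$. Replace any $0$ among $k,l$ by the index in $X'$ of the cluster containing the element concerned. We call the result the \emph{witness} of $(i,j)$. It is disjoint from $\{i,j\}$, and $\|x_i+x_j-x_k-x_l\|\leq4$.

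Let $U$ be the set of indices occurring in the $b$ pairs and their witnesses. Each of them has a $(Z_1\cup[h])$-neighbour: this is clear for members of $X'\cup[h]$, and follows from $(*)$ for the rest. Hence $|U|\leq2u+qh$. Since $|U|\geq b/h>16u$, it follows that $|U|\leq2qh$.

Consider the pairs with a given witness. If two of them share an index, their other indices are close and so lie in $E$. The shared index is therefore $j$ in both. Group these pairs by the value of $j$. Pairs in different groups are disjoint, and a group has at most $q$ members because no $i\in[m']$ is crowded. Order the groups. Match each pair in the first group with the witness, and each pair in a later group with some pair in the preceding group. Doing this for every witness, we obtain $b$ relations, one for each pair counted in \eqref{bad}, and no pair is a side of more than $3q$ of them.

Repeatedly delete an index which occurs in fewer than $b/2|U|$ of the remaining relations, together with these relations. More than $b/2$ relations survive, so the set $J$ of indices occurring in them has $|J|>b/2h>8u$. Each $v\in J$ occurs in at least $b/2|U|>4u/q$ surviving relations, from which we may greedily choose at least $u/2q^2$ without common sides. Choose $Z\subseteq J$ at random with $\pi=1/4q$. Since $\sqrt u/q^3=u^{1/8}$ is large, Lemma \ref{random} shows that the expectation of $\nu(Z_1\cup Z)$ is at least $|J|/2$. By \eqref{sep} it is at most $2u+|J|/4$. This contradicts $|J|>8u$, and proves \eqref{bad}.

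A bad pair with $j\notin E$ has $i\geq1$, so $n_i+n_j\leq2n_i$. By \eqref{bad} and partial summation, these pairs contribute at most $32un$ to $\sum_{\rm bad}(n_i+n_j)$. Each $j\in E$ contributes at most $3n$. The sum of $n_i+n_j-1$ over all pairs is $F(m'+1)\geq F(m)-2un$. Consequently
\begin{equation}\label{weights}
\sum_{\rm bad}(n_i+n_j)=O(un),\qquad\sum_{\rm good}(n_i+n_j-1)\geq F(m)-O(un).
\end{equation}

Suppose that distinct good pairs $(i,j)$ and $(k,l)$, with $k\leq i$, have intersecting sumsets. By $(*)$ and the definition, $k<i$ and $l=j$. Then $i\in E_0$, and $k\in E_0$ unless $k=0$. In (ii) this is impossible, so the good sumsets are disjoint and \eqref{weights} gives the result.

For (i), replace $A_i+A_j$ by $A_i+x_j$ for each good pair with $j\geq1$ and $i\in E_0\cup\{0\}$. The sets are now disjoint. Apply Cauchy--Davenport to the unchanged ones. The changed ones fall short of $n_i+n_j-1$ by at most $(u+1)n$ in total, so \eqref{weights} again suffices.
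\end{proof}

\section{Finding a small simplex}\label{sec5}

We now prove Theorem \ref{thm4} when $t$ is comparable with $n$. The case in which $A$ is spread over many clusters needs two facts about intervals. One is the $3k-4$ theorem for distinct summands \cite{ls,stan}: if $B,B'\subseteq\Z$ and $|B+B'|=|B|+|B'|-1+\xi$ with $\xi\leq\min(|B|,|B'|)-3$, then $\diam B\leq|B|-1+\xi$. The same conclusion is elementary when $\xi=0$ and $|B'|\geq2$. The other fact is as follows.

\begin{lemma}\label{interval}
Let $B\subseteq G$ have $w+1\geq2$ elements and lie in an interval of length $l\leq\sigma w$, where $\sigma\leq7$. Let $Y\neq\emptyset$ satisfy $|Y+B|=|Y|+w+\xi<N/14$. Then $Y$ splits into at most $1+\xi/w$ parts, lying in intervals of total length at most $3\sigma(|Y|-1+\xi)$.
\end{lemma}

\begin{proof}
Some two cyclically consecutive elements of $Y$ are more than $l$ apart. Otherwise every interval of length $2l$ would contain $|B|$ elements of $Y+B$, giving $|Y+B|\geq N/2\sigma$. Cut $Y$ at all such gaps. The parts $Y'$ have disjoint sumsets $Y'+B$, which may be computed in $\Z$. As $|Y'+B|\geq|Y'|+w$, there are at most $1+\xi/w$ parts.

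It remains to show that a part of length $\lambda>0$ has $|Y'+B|-|B|\geq\lambda/3\sigma$. If $\lambda\leq l$, then $B$ meets at least $|B|\lambda/2l$ residue classes modulo $\lambda$, and each contains an element of $(B+\lambda)\setminus B$. If $\lambda>l$, a greedy choice gives at least $1+\lambda/3l$ elements of $Y'$ more than $l$ apart, and so as many disjoint translates of $B$.
\end{proof}

\begin{lemma}\label{descent}
Let $\eta>0$, and let $A\subseteq G$ satisfy $t\geq\eta n$. Then $A$ lies in a simplex with $D+2\log^+(V/n)\leq d+O_\eta(1)$.
\end{lemma}

\begin{proof}
All constants in this proof may depend on $\eta$. We may suppose that every simplex containing $A$ has $D+2\log^+(V/n)>d+10$. Since $G$ is a simplex with $D=1$ and $V=N$, and $|2A|\leq F(d+1)\leq(d+2)n$, we have
\begin{equation}\label{sparse}
N>\exp((d+9)/2)\,n>14|2A|.
\end{equation}
Say that a decomposition has \emph{complexity} at most $s$ if its rank is at most $s$ and its volume at most $\exp(s)n$. By Lemma \ref{merge}(ii), every such decomposition (with $s\geq2$) satisfies
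\begin{equation}\label{nowin}
0\leq\nu(Z)\leq4(m-d)+O(|Z|+s\log s)\qquad\text{for all }Z.
\end{equation}

Call $s$ \emph{admissible} if there is a decomposition of complexity at most $s$ with $m\leq d+s$. The decomposition into singletons, with the norm of rank $0$, shows that $n$ is admissible. We shall prove that if $s$ is admissible and larger than a constant, then $s/2$ is admissible. Some $s=O(1)$ is then admissible, and Lemma \ref{merge}(ii) with $Z=\emptyset$ finishes the proof.

\emph{Step 1: reducing the complexity.} We construct a decomposition with
\begin{equation}\label{step1}
\text{at most $d+s^{17/16+o(1)}$ clusters and complexity at most $s^{15/16+o(1)}$,}
\end{equation}
where $o(1)$ refers to $s\to\infty$. It is enough to make the sum of the radii at most $s^{O(1)}$, since we can then dilate. If $d\leq s\log^2s$, we simply apply Lemma \ref{cover} with $B=A$ and $u=s\log^2s+2$.

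So let $d>s\log^2s$, and take a decomposition showing that $s$ is admissible. By \eqref{nowin} there is an integer $u\asymp s\log s$ with $|m-d|\leq u$ and $\nu(Z)\leq u+O(|Z|)$. In particular $|E_0|\leq2u$ and $|2A|-F(m)\leq(u+1)n$. Thus Lemma \ref{count}(ii) applies, with $O(u)$ in place of $u$, to every nonempty $X\supseteq E_0$ of size $O(u)$. It shows that only $O(u)$ pairs $\{0,j\}$ are bad, and that
\begin{equation}\label{excess}
\sum_{\rm good}e_{ij}+\sum_{\rm bad}(n_i+n_j)=O(un),\qquad|2A_0|=O(un).
\end{equation}
Call $w_i=n_i-1$ the \emph{mass} of $A_i$. The total mass is $W=n-m\geq\eta n/2$. Let $C_1$ be a large integer constant.

\emph{Case 1: some set of at most $C_1u$ clusters has mass at least $W/10$.} Let $X$ consist of their indices together with $E_0$, and put $B_0=\bigcup_{i\in X}A_i$, so that $|B_0|\gg n$. For $i\notin X$ put
\[\varepsilon_i=\frac{|B_0+A_i|-|B_0|}{|B_0|}=\frac{w_i+e_{0i}}{|B_0|}.\]
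By \eqref{excess}, the sum of $\varepsilon_i$ over the good pairs $\{0,i\}$ is $O(u)$. Form $X_1$ by adding to $X$ all $i$ for which $\{0,i\}$ is bad or $\varepsilon_i>1/2$. Then $|X_1|=O(u)$. Applying \eqref{excess} to $X_1$, we see that $B=\bigcup_{i\in X_1}A_i$ has $|2B|=O(u|B|)$.

Apply Lemma \ref{cover} to $B_0\subseteq B$; its condition on $N$ holds by \eqref{sparse}. This splits $B$ into $O(u^{17/16})$ clusters of radius at most $2$. Keep the clusters $A_i$ with $i\notin X_1$. For $a\in A_i$ we have $\varepsilon(a-x_i)\leq\varepsilon_i$, so by \eqref{thin} their radii in the new norm have sum $O(u)$. This gives \eqref{step1}.

\emph{Case 2: every set of at most $C_1u$ clusters has mass less than $W/10$.} The implied constants in this case do not depend on $C_1$, and we choose $C_1$ large in terms of them. Take $X=E_0\cup\{1\}$. For $j\notin X$ with $w_j\geq1$ put
\[f_j=\sum_{i=1}^m\min(e_{ij}/w_j,1).\]
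Then $\sum w_jf_j=O(un)$, by \eqref{excess} and because the terms with $i\in X$ contribute at most $|X|W$. So, for a suitable constant $C_2$, the clusters with $f_j\leq C_2u$ have mass at least $4W/5$. Call them \emph{typical}.

Choose $w^*$ so that the clusters with $w_j\leq w^*$, and those with $w_j\geq w^*$, each have mass at least $W/2$. There are more than $C_1u$ of the latter, so $C_1uw^*<W/10$. The typical clusters with $w_j\leq w^*$ therefore have mass at least $3W/10>3C_1uw^*$. Hence more than $C_1u$ of them have masses in one range $(2^{-h-1}w^*,2^{-h}w^*]$, $h\geq0$. Fix one of these, $A_j$. At most $100C_2u$ indices $i$ have $e_{ij}\geq w_j/100$, so some $A_i$ with mass in the same range has $e_{ij}<w_j/100$.

The set $A_i\cup A_j$ has bounded doubling, by the Pl\"unnecke--Ruzsa inequality. Its density is very small by \eqref{sparse}, so \eqref{gr} puts it in a progression of length less than $N/2$. We may therefore apply the $3k-4$ theorem; note that either $e_{ij}=0$ or $w_j>100$. After multiplying $A$ by a nonzero residue, we find that $A_j$ lies in an interval of length at most $1.01w_j$.

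Let $X_1=X\cup\{i:e_{ij}\geq w_j\}$, so that $|X_1|=O(u)$. By Lemma \ref{interval}, each $A_i$ with $i\notin X_1$ lies in one interval of length at most $3.03(w_i+e_{ij})$. These lengths have sum $O(W+w_jf_j)=O(un)$, and the length is at most $7w_i$ if $w_i\geq w^*$.

Now apply \eqref{excess} to $X_1$, with $A_0=\bigcup_{i\in X_1}A_i$. The clusters with $i\notin X_1$, $w_i\geq w^*$ and $\{0,i\}$ good have mass at least $2W/5$, so one of them has $e_{0i}=O(uw_i)$. Lemma \ref{interval}, with this cluster as $B$, splits $A_0$ into $O(u)$ parts lying in intervals of total length $O(un)$. We have obtained a decomposition with $m+O(u)$ clusters, for the norm of rank one with $q_1=1$ and $L_1=O(un)$. This again gives \eqref{step1}.

\emph{Step 2: reducing the number of clusters.} Consider a decomposition of complexity at most $s^{0.95}$ with $s/2<v:=m-d\leq s^{17/16+o(1)}$. As $m\leq n$ and $t\geq\max(v,\eta n)$,
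\[F(m)-|2A|\geq F(m)-F(d+1)\geq\tfrac12(v-1)(t-2)\gg vn.\]
For a small constant $c>0$, the conclusion of Lemma \ref{count}(i) therefore fails with $u=cv$. Taking $X=\{1\}$, we find a set $Z$ with
\[\nu(\{1\}\cup Z)>cv+(cv)^{1/8}|Z|.\]
By \eqref{nowin} the left side is $O(v+|Z|)$. Hence $|Z|\ll v^{7/8}\leq s^{119/128+o(1)}$, and the left side is $O(v)$.

Apply Lemma \ref{merge}(i) to $\{1\}\cup Z$. This replaces $v$ by at most $(1-c/2)v$. It adds $|Z|+1$ to the rank, and it adds $O(\log s)$ times the new rank to the logarithm of the volume. Starting from \eqref{step1}, we reach $m\leq d+s/2$ after $O(\log s)$ such steps. Since $119/128<15/16$, the complexity is at most $s^{15/16+o(1)}\leq s^{0.95}$ throughout. Thus $s/2$ is admissible.
\end{proof}

\section{Completing the proofs}\label{sec6}

Call $\binom{n+1}2-|2A|$ the \emph{deficiency} of $A$. Then $t$ is the least positive integer for which $\binom t2$ is at least the deficiency. Let a nonempty subset $A'\subseteq A$ have parameters $n'$ and $t'$, so that $t'\leq t$, and suppose that $n'\leq20t'$. Apply Lemma \ref{descent} to $A'$, and add a generator of length $1$ for each element of $A\setminus A'$. We see that $A$ lies in a simplex with
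\begin{equation}\label{extend}
D+2\log^+(V/t)\leq n-t'+O(1).
\end{equation}
Also, $A$ always lies in the \emph{trivial simplex}, with $D=n-1$ and $V=1$.

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $M$ be a large constant. As long as possible, delete an element $a$ such that fewer than $M$ of the sums $a+b$ within the current set have another representation there as an unordered sum. Each deletion lowers the deficiency by less than $M$. Let $A'$ be what remains, and $n'=|A'|$.

Decompose $A$ into singletons, with the norm of rank $0$, and choose $Z\subseteq A'$ at random with a small constant probability $\pi$. If $M$ is large enough, Lemma \ref{random} shows that $\nu(Z)$ has expectation at least $n'/2$. By Lemma \ref{merge}(ii), some $Z$ gives a simplex with $D+2\log V\leq n-n'/10+O(1)$. This suffices if $n'\geq10t$. The trivial simplex suffices if $t\leq10\sqrt{Mn}$, since then $t=O(n/t)$.

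In the remaining case $A'$ has positive deficiency, and $t'^2\geq(t-2)^2-2Mn$. Hence $t'\geq t/2\geq n'/20$ and $t'\geq t-O(n/t)$, and we apply \eqref{extend}.
\end{proof}

We next observe that at least one of the following holds.
\begin{enumerate}
\item[(a)] $A$ lies in a simplex with $D+2\log^+(V/t)\leq d+O(1)$.
\item[(b)] $A$ has a dimension bound $f$ with $0\leq f\leq d-4t$.
\end{enumerate}
Indeed, let $A'$ be the set of the $n'$ elements occurring in nontrivial equations $a+b=a'+b'$. It has the same deficiency as $A$. If $n'\leq20t$ we get (a) from \eqref{extend}, or from the trivial simplex if $n'=0$. Otherwise the corresponding vectors $\mathbf e_a+\mathbf e_b-\mathbf e_{a'}-\mathbf e_{b'}\in\R^A$ have rank $R\geq n'/4>5t$. They are orthogonal to the affine functions on any real copy of $A$, so $n-1-R$ is a dimension bound (compare \cite{kl}). This gives (b).

\begin{proof}[Proof of Theorem \ref{thm1}]
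The definition of $\delta$ says that $N=C(t/d)(2/\delta)^d$. In case (a) we have $D\leq d+O(1)$ and $V\ll t\exp((d-D)/2)$. As $\exp(1/2)<2$, this gives
\[L^DV/(D+1)\ll L^dt/d\qquad(2\leq L\leq4).\]
So \eqref{diam} follows from Lemma \ref{geom}(ii) with $f=d$ if $\delta\leq1/2$, and from Lemma \ref{geom}(iii) if $1/2<\delta<1$. It is trivial if $\delta\geq1$. When $|2A|\leq n^2/3$, case (a) holds by Theorem \ref{thm4}. In case (b) with $\delta\leq1/3$, apply Lemma \ref{geom}(ii) to the trivial simplex, noting that
\[4^{n-1}(2\delta)^{4t-d}/n\leq(2/\delta)^d\big(4(2/3)^4\big)^t/n\leq(2/\delta)^d/d.\]
This proves \eqref{diam}. In all cases, therefore, $\diam A\leq3\delta N\ll\alpha^{1/d}N$.

For the last assertion fix $n$ and $d$, and let $\tilde A=\{0,\mathbf e_1,2\mathbf e_1,\dots,t\mathbf e_1,\mathbf e_2,\dots,\mathbf e_d\}\subseteq\Z^d$. It has $n$ elements and $F(d)$ sums. Define $\Omega$ as in \S\ref{sec2}, with lengths $t,1,\dots,1$. Let $\Gamma$ be the lattice of forms $\theta$ for which $t\theta_1,\theta_2,\dots,\theta_d$ are integers with sum divisible by $d+1$. It has determinant $(d+1)/t$ and no nonzero point interior to $2\Omega$.

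The sublattices of $\Z^d$ of prime index $N$, rescaled, become equidistributed among lattices of a given determinant as $N\to\infty$ \cite{gm}. So we can choose surjections $\phi:\Z^d\to G$ such that the dual of $\ker\phi$, multiplied by $((d+1)N/t)^{1/d}$, tends to $\Gamma$. For large $N$ the set $A=\phi(\tilde A)$ is Freiman isomorphic to $\tilde A$. If $r\neq0$ and $\{ra:a\in A\}$ lies in an interval of length $\beta N<N/2$, then $r\phi/N$ lifts to a nonzero form in $\beta\Omega$ which is integral on $\ker\phi$. Hence $\diam A\geq(2-o(1))\big(t/((d+1)N)\big)^{1/d}N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Theorem \ref{thm4} gives a simplex with
\begin{equation}\label{two}
2^DV\leq C^{n/t}t2^d,
\end{equation}
so Lemma \ref{geom}(i) settles $k=2$. Let $k\geq3$. In case (a) we have $2^D(k/2)^dV\ll tk^d$. In case (b) the trivial simplex has $2^D(k/2)^fV\leq2^{n-1}(k/2)^{d-4t}\leq k^d$. Either way Lemma \ref{geom}(i) applies.

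For the converse we extend the construction of \cite{lev}. Put $t=n-d$ and $x_i=\lceil N/k^i\rceil$, so that $x_0=N$ and $x_d\leq t$. Let $A$ be any $n$-element set of residues containing $0,1,\dots,t$ and $x_1,\dots,x_{d-1}$. Its deficiency is at least $\binom t2$, so $|2A|\leq F(d)$. Suppose that $\psi$ is an $F_k$-isomorphism into $\Z$ with $\psi(0)=0$. Then $\psi(j)=j\psi(1)$ for $0\leq j\leq t$. We have $kx_i=x_{i-1}+c_i$ with $0\leq c_i<k$. Writing the right side with $c_i$ ones and $k-1-c_i$ zeros, we get $\psi(x_i)=x_i\psi(1)$ by downward induction. For $i=0$ this gives $\psi(1)=0$, which is absurd.
\end{proof}

\emph{Remark.} Take $k=2$, $d=n-1$ and $2^{n-2}<N\leq2^{n-1}$ in this construction. The equations $2x_i=x_{i-1}+c_i$ show that the resulting set has deficiency at least $n-1$. Its own parameters therefore satisfy $t\gg\sqrt n$ and $t2^d=o(N)$. Thus $C^{n/t}$ cannot be replaced by a constant.

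\begin{proof}[Proof of Theorem \ref{thm3}]
We begin with the lower bounds. We may assume that $2\leq n\leq N/2$. If $n\geq K^2$, then $d\leq K+1$ and $t\geq n-2K+2\geq n/2$, so Theorem \ref{thm2} shows that a non-rectifiable set has $\alpha\gg2^{-K}$.

The other two bounds decrease with $K$, and for sets of bounded doubling they follow at once from Theorem \ref{thm2}. So we may suppose that $K=|2A|/n$ and that $K$ is large. From $F(d)\leq Kn\leq F(d+1)$ we get
\[K\leq d+2,\qquad 2K-2\geq d+g,\qquad\text{where }g=d(t-1)/n=(t-1)(1-t/n).\]

Let $A$ be non-rectifiable of order $2$. We must show that $N\ll n2^{d+g}/K$. If $t\geq n/2$, then $N\ll n2^d$ and $K\ll2^g$. If $C'\sqrt n\leq t<n/2$, with $C'$ a large constant, then $N\leq C^{n/t}t2^d\leq t2^{d+t/4}\ll2^{d+g}$. If $t<C'\sqrt n$, then $g\geq t-O(1)$, and the trivial simplex gives $N\leq2^{n-1}\ll2^{d+g}$. As $K\leq n$, this suffices.

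Let $A$ be non-rectifiable of order $k\geq3$. We must show that $N\leq nk^{2K-2}/(2K-1)$. Since $t(2K-1)/n\ll g+1$, this follows from $N\leq Ctk^d$ unless $g=O(1)$. In that case $t=O(1)$, because $d$ is large, and so $n-O(1/n)\leq2K-1\leq n$. The trivial simplex gives $N\leq2^{n-1}(k/2)^d$. For $t=1$ this is exactly the required bound. For $t\geq2$ it is at most $2k^{n-2}\leq k^{n-1.3}\leq k^{2K-2}$.

For the upper bounds we may assume that $K\geq2$. Use the converse in Theorem \ref{thm2} with the largest permitted prime $N$. Taking $n=\lfloor2K\rfloor-1$ and $d=n-1$ gives $c_2(K)\ll K4^{-K}$ and, by the prime number theorem, the asymptotic equality for $k\geq3$. Taking $d=\lfloor K\rfloor-1$ and $n$ large gives large sets of density $O(2^{-K})$.
\end{proof}

\section{One-dimensional sets of integers}\label{sec7}

A set $A\subseteq\Z$ with $n\geq2$ elements is \emph{one-dimensional} if $1$ is a dimension bound for it. Suppose that
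\[|2A|=cn-\binom{c+1}2+b+2,\qquad 2\leq c\leq n-2,\quad1\leq b\leq n-c-1.\]
For one-dimensional sets, Freiman's volume conjecture asserts that
\begin{equation}\label{conj}
\diam A\leq2^{c-2}(n-c+b+1).
\end{equation}
Freiman and Serra \cite{fs} show that this value is attained, and prove the conjecture for a class of sets which they call chains.

\begin{theorem}
Every one-dimensional set $A\subseteq\Z$ satisfies $\diam A\leq C^{n/t}t2^d$. In particular \eqref{conj} holds up to a factor depending only on $\varepsilon$ whenever $|2A|\leq(\frac12-\varepsilon)n^2$.
\end{theorem}

\begin{proof}
Reduce $A$ modulo a very large prime, take a simplex satisfying \eqref{two}, and use the notation of the proof of Lemma \ref{geom}. The lattice $\Lambda$ has rank one, and we identify it with $\Z$. A translate of $\tilde A$ has an image $B\subseteq\Lambda$ which is Freiman isomorphic to $A$. The graph of this isomorphism is another copy of $A$, so it lies on a line. Hence $\diam B=\diam A$.

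Let $v\in\tilde A-\tilde A$ have image $l\neq0$ in $\Lambda$. Take a basis of $U_2$ from $R_2$, add $v$, and complete to a basis of $\R^D$ with unit vectors. The determinant is a nonzero multiple of $l$, and is at most $2^DV$ in absolute value. Thus $\diam B\leq2^DV$, which proves the first claim.

For the second, note that $|2A|<F(c)$, so $d\leq c-1$ and $t2^d\leq(n-c+1)2^{c-1}$. Finally, the hypothesis on $|2A|$ gives $t\geq\sqrt{2\varepsilon}\,n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bilu} Y. Bilu, \emph{Structure of sets with small sumset}, Ast\'erisque \textbf{258} (1999), 77--108.

\bibitem{blr} Y. Bilu, V. F. Lev and I. Z. Ruzsa, \emph{Rectification principles in additive number theory}, Discrete Comput. Geom. \textbf{19} (1998), 343--353.

\bibitem{cassels} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{chang} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

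\bibitem{ez} C. Even-Zohar, \emph{On sums of generating sets in $\Z_2^n$}, Combin. Probab. Comput. \textbf{21} (2012), 916--941.

\bibitem{ezl} C. Even-Zohar and S. Lovett, \emph{The Freiman--Ruzsa theorem over finite fields}, J. Combin. Theory Ser. A \textbf{125} (2014), 333--341.

\bibitem{freiman} G. A. Freiman, \emph{Foundations of a structural theory of set addition}, Transl. Math. Monographs \textbf{37}, Amer. Math. Soc., 1973.

\bibitem{fs} G. A. Freiman and O. Serra, \emph{On doubling and volume: chains}, arXiv:1608.04916.

\bibitem{gm} D. Goldstein and A. Mayer, \emph{On the equidistribution of Hecke points}, Forum Math. \textbf{15} (2003), 165--189.

\bibitem{gr} B. Green and I. Z. Ruzsa, \emph{Sets with small sumset and rectification}, Bull. London Math. Soc. \textbf{38} (2006), 43--52.

\bibitem{gt} B. Green and T. Tao, \emph{Freiman's theorem in finite fields via extremal set theory}, Combin. Probab. Comput. \textbf{18} (2009), 335--355.

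\bibitem{jkr} Y. Jing, Z. Kong and S. Roy, \emph{Projection and fibering in groups of bounded exponent}, arXiv:2609.13021.

\bibitem{kk} N. H. Katz and P. Koester, \emph{On additive doubling and energy}, SIAM J. Discrete Math. \textbf{24} (2010), 1684--1693.

\bibitem{kl} S. V. Konyagin and V. F. Lev, \emph{Combinatorics and linear algebra of Freiman's isomorphism}, Mathematika \textbf{47} (2000), 39--51.

\bibitem{lev} V. F. Lev, \emph{The rectifiability threshold in abelian groups}, Combinatorica \textbf{28} (2008), 491--497.

\bibitem{ls} V. F. Lev and P. Y. Smeliansky, \emph{On addition of two distinct sets of integers}, Acta Arith. \textbf{70} (1995), 85--91.

\bibitem{rag} R. Raghavan, \emph{Improved bounds for the Freiman--Ruzsa theorem}, arXiv:2512.11217.

\bibitem{sanders} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{schinzel} A. Schinzel, \emph{An inequality for determinants with real entries}, Colloq. Math. \textbf{38} (1978), 319--321.

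\bibitem{schoen} T. Schoen, \emph{Near optimal bounds in Freiman's theorem}, Duke Math. J. \textbf{158} (2011), 1--12.

\bibitem{stan} Y. Stanchescu, \emph{On addition of two distinct sets of integers}, Acta Arith. \textbf{75} (1996), 191--194.

\bibitem{tv} T. Tao and V. H. Vu, \emph{Additive combinatorics}, Cambridge Univ. Press, 2006.

\end{thebibliography}

\end{document}
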